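\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\section}[block]{\centering\large\scshape}{\S\thesection.}{0.55em}{}
\titleformat{\subsection}[block]{\bfseries}{\thesubsection.}{0.5em}{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}\ }

\title{On Large Sets of Non-Uniform Baranyai Factorizations\\
and the Chromatic Index of Kneser Graphs}
\author{Claude}
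\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kneser graph $K(n,k)$ has the $k$-subsets of $[n]$ as vertices, with
disjoint sets adjacent. A $1$-factor of the odd graph $K(2k+1,k)$ is a
non-uniform Baranyai factorization with block sizes $k,k,1$, and a
$1$-factorization of this graph is a large set of them. The problem of
whether such a large set exists goes back to Biggs (1972). We prove that, for
all sufficiently large $n$ and every $k<n/2$, the graph $K(n,k)$ is
$1$-factorable if and only if $\binom nk$ is even. This confirms the
conjectured chromatic index of all large odd graphs. The same proof shows
that a $d$-regular graph of even order and large degree is $1$-factorable
whenever its nontrivial eigenvalues have absolute value at most
$d-\sqrt d\log^{20}d$. Ferber and Jain had proved this under the bound
$d^{1-\varepsilon}$. It follows that a conjecture of Cioab\u a, Guo, and
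Haemers on strongly regular graphs has at most finitely many exceptions.
\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{\textit{2020 Mathematics Subject
Classification.} Primary 05C70; Secondary 05C15, 05C48, 05C65.
\textit{Key words and phrases.} Baranyai's theorem, large set,
$1$-factorization, Kneser graph, odd graph, spectral gap.}}

\section{Introduction}

A \emph{$1$-factor} of a graph or hypergraph is a set of edges covering each
vertex exactly once. The graph or hypergraph is \emph{$1$-factorable} when its
edge set is a disjoint union of $1$-factors. Graphs in this paper are finite
and simple. A $1$-factorable $d$-regular graph has chromatic index $d$, and
by Vizing's theorem every other $d$-regular graph has chromatic index $d+1$.

Baranyai \cite{Baranyai} proved that $\binom{[n]}k$ is $1$-factorable whenever
$k\mid n$. Unions of several levels were studied by Brouwer and Tijdeman
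\cite{BT} and by He, Huang, and Ma \cite{HHM}. Recently Gao and Li \cite{GL}
decided, for each fixed set of levels, which large $n$ admit a
$1$-factorization. Call the list of block sizes of a $1$-factor its
\emph{type}. These results rest on a realization principle: every list of
types that supplies the correct number of sets of each size comes from an
actual factorization. See \cite[Theorem~3.1]{Bahmanian} for a version with
multiplicities, and \cite{CGL} for a minimum degree version of Baranyai's
theorem.

Once a design is known to exist, the customary next question is whether there
is a \emph{large set} of them. Here this asks whether \emph{all} $1$-factors
of a given type can be partitioned into factorizations. The realization
principle does not answer this, because it cannot stop two factorizations
from sharing a $1$-factor. Already for the type $(k,k,1)$, the question is an
old open problem.

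Let $k\ge2$. A \emph{Baranyai factorization of type $(k,k,1)$} is a family of
partitions of $[2k+1]$ into blocks of sizes $k,k,1$ in which each $k$-set
occurs exactly once. Each singleton then occurs
\[
 \frac12\binom{2k+1}k-\binom{2k}{k-1}=\frac{C_k}2
\]
times, where $C_k$ is the $k$th Catalan number. Thus the family is a
$1$-factorization of the non-uniform hypergraph formed by the $k$-sets and
$C_k/2$ copies of each singleton. Such a family exists exactly when $C_k$ is
even, that is, when $k+1$ is not a power of two.

The \emph{Kneser graph} $K(n,k)$ has vertex set $\binom{[n]}k$, and two
vertices are adjacent when they are disjoint. The graphs $K(2k+1,k)$ are the
\emph{odd graphs}. Their edges are the partitions of type $(k,k,1)$, so a
large set of Baranyai factorizations of this type is precisely a
$1$-factorization of $K(2k+1,k)$. For $k=2$ this is the Petersen graph, which
has none. Biggs \cite{Biggs72} raised the general question as the problem of
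the footballers of Croam, and Meredith and Lloyd \cite{ML} solved the first
cases. The expected answer is as follows; see \cite{FW,Biggs79}.

\begin{conjecture}\label{conj:odd}
For $k\ge3$, the odd graph $K(2k+1,k)$ is $1$-factorable unless $k+1$ is a
power of two.
\end{conjecture}

The conjecture would follow from the Hamilton decomposition conjecture of
Meredith and Lloyd. Odd graphs have explicit $2$-factorizations \cite{JK},
and every connected Kneser graph other than the Petersen graph is now known
to be Hamiltonian \cite{MNW,MMN}. To our knowledge, however,
Conjecture~\ref{conj:odd} had been verified only for finitely many odd graphs
of even order.

Two general theorems apply to denser Kneser graphs. For a $d$-regular graph
$G$ with adjacency eigenvalues $d=\lambda_1\ge\dots\ge\lambda_N$, put
$\lambda(G):=\max_{i\ge2}|\lambda_i|$. Logarithms are natural.

\begin{proposition}[\cite{CKLOT,FJ}]\label{prop:old}
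Fix $\varepsilon>0$. A $d$-regular graph $G$ of even order $N$ with $d$
sufficiently large is $1$-factorable if either
\begin{enumerate}
\item $d\ge N/2$ \textup{(}Csaba, K\"uhn, Lo, Osthus, and Treglown\textup{)}, or
\item $\lambda(G)\le d^{1-\varepsilon}$ \textup{(}Ferber and Jain\textup{)}.
\end{enumerate}
\end{proposition}

For $K(n,k)$, the first condition needs $k=O(\sqrt n)$, and the second needs
$k$ to be bounded. Odd graphs are far from both: their degree is logarithmic
in their order, and $\lambda=d-1$. Our main result covers every $k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and
$1\le k<n/2$,
\[
 K(n,k)\text{ is $1$-factorable}
 \quad\Longleftrightarrow\quad \binom nk\text{ is even}.
\]
\end{theorem}

\begin{corollary}\label{cor:large}
Conjecture~\ref{conj:odd} holds for all sufficiently large $k$. Equivalently,
for large $k$, a large set of Baranyai factorizations of type $(k,k,1)$ exists
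whenever a single such factorization exists.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a general criterion. Let $W$ be the
adjacency matrix of a $d$-regular graph $G$ divided by $d$, and put
\[
 \gamma:=1-\frac{\lambda(G)}d,\qquad \beta_g:=\max_{u,v}W^g(u,v)\quad(g\ge1).
\]
The numbers $\beta_g$ are nonincreasing in $g$, and $\beta_1=1/d$.

\begin{theorem}\label{thm:criterion}
For each $g\ge1$ there is $d_0$ with the following property. Let $G$ be a
$d$-regular graph of even order, with $d\ge d_0$ and
\begin{equation}\label{eq:hyp}
 \gamma\ge\sqrt{\beta_g}\,\log^{20}d.
\end{equation}
Suppose also that
\[
 \textup{(a)}\ \ \gamma d\ge\log^{20}d\qquad\text{or}\qquad
 \textup{(b)}\ \ G\text{ is an odd graph}.
\]
Then $G$ decomposes into $\lceil\log^2d\rceil+1$ regular bipartite spanning
subgraphs. In particular, $G$ is $1$-factorable.
\end{theorem}

The case $g=1$ strengthens Proposition~\ref{prop:old}(2) considerably. It also
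applies to the conjecture of Cioab\u a, Guo, and Haemers \cite{CGH} that the
Petersen graph is the only connected strongly regular graph of even order
without a $1$-factorization. They proved this for large graphs other than
block graphs of Steiner $2$-designs and their complements.

\begin{corollary}\label{cor:spectral}
\begin{enumerate}
\item[(i)] For sufficiently large $d$, every $d$-regular graph $G$ of even
order with $\lambda(G)\le d-\sqrt d\log^{20}d$ is $1$-factorable.
\item[(ii)] All but finitely many connected strongly regular graphs of even
order are $1$-factorable.
\end{enumerate}
\end{corollary}

We have not computed $n_0$. Conjecture~\ref{conj:odd} is therefore not settled
here for the finitely many smaller $k$, and we do not prove the Hamilton
decomposition conjecture.

The proof starts from a random balanced bipartition and divides the edges
inside its two parts into a few bipartite classes. One integral flow completes
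each class to a regular bipartite graph, using a private reservoir of crossing
edges. What remains is again regular and bipartite, so K\"onig's theorem
finishes. Splitting by random bipartitions and ending with K\"onig's theorem
are ideas from \cite{PR,FJ}. Those proofs also extend individual matchings
one at a time. We avoid that step, and so expansion never has to survive the
removal of earlier matchings. The main work is to show that the reservoirs
have enough capacity across every cut. In case (a) we use fingerprints in the
manner of Sapozhenko \cite{Sap}. In case (b) we reroute edges around hexagons,
as in the comparison method of Diaconis and Saloff-Coste \cite{DS}.
Section~\ref{sec:2} collects the tools and defines the random construction.
Section~\ref{sec:3} proves the theorems and corollaries.

\section{Preliminaries}\label{sec:2}

Until Section~\ref{sec:end}, fix $g$ and a graph $G=(V,E)$ satisfying the
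hypotheses of Theorem~\ref{thm:criterion}, with $d$ sufficiently large in
terms of $g$. Put
\[
 N:=|V|,\quad \beta:=\beta_g,\quad m:=\lceil\log^2d\rceil,\quad
 t:=md\sqrt\beta,\quad \theta:=m^3\sqrt\beta.
\]
Thus $\theta d=m^2t$, and $\theta\le m^3/\sqrt d<1$. For a real function $\phi$
we write $\phi(S):=\sum_{x\in S}\phi(x)$.

\subsection{The double cover and flows}

Let $\Gamma$ be the bipartite graph on $V\times\{0,1\}$ in which $(u,0)$ and
$(v,1)$ are adjacent when $uv\in E$. Each vertex and each edge of $G$ has two
\emph{lifts} in $\Gamma$. For $S\subseteq V(\Gamma)$, let $\partial S$ be the
set of edges of $\Gamma$ with exactly one end in $S$, and let
$S^c:=V(\Gamma)\setminus S$. Let $\widetilde W$ be the adjacency matrix of
$\Gamma$ divided by $d$, and put
\[
 Q:=\tfrac12\widetilde W^g(I+\widetilde W).
\]
The matrix $Q$ is symmetric and doubly stochastic. It annihilates the function
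$(v,i)\mapsto(-1)^i$.

\begin{lemma}\label{lem:smooth}
Every $S\subseteq V(\Gamma)$ satisfies
\begin{equation}\label{eq:exp}
 |\partial S|\ge\tfrac12\gamma d\min\{|S|,|S^c|\}.
\end{equation}
If $\phi:V(\Gamma)\to\mathbb R$ has total sum zero, then also
\begin{equation}\label{eq:smooth}
 |\phi(S)|\le\left(\frac{2(g+1)\|\phi\|_\infty}{d}
   +\frac{2\|Q\phi\|_\infty}{\gamma d}\right)|\partial S|.
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $\Gamma$ are $\pm\lambda_i$, so its second largest
eigenvalue is $(1-\gamma)d$. Evaluating the Laplacian form at $\one_S$ gives
$|\partial S|\ge\gamma d|S||S^c|/(2N)$, which implies \eqref{eq:exp}.

We have $\|\one_S-\widetilde W\one_S\|_1=2|\partial S|/d$, and $\widetilde W$
does not increase the $\ell^1$ norm. Telescoping gives
$\|\one_S-Q\one_S\|_1\le2(g+1)|\partial S|/d$. Now
\[
 \phi(S)=\langle\phi,\one_S-Q\one_S\rangle+(Q\phi)(S).
\]
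Since $Q\phi$ has sum zero, the last term has absolute value at most
$\|Q\phi\|_\infty\min\{|S|,|S^c|\}$. Apply \eqref{eq:exp}.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $B$ be a bipartite graph on $Z=Z^0\cup Z^1$ and let $h:Z\to\mathbb Z$. Put
$\phi(x):=(-1)^i\bigl(\frac12\deg_B(x)-h(x)\bigr)$ for $x\in Z^i$. If
$|\phi(U)|\le\frac12e_B(U,Z\setminus U)$ for every $U\subseteq Z$, then $B$ has
a spanning subgraph with degree function $h$.
\end{lemma}

\begin{proof}
Give each edge capacity $1/2$ in both directions. By the max-flow min-cut
theorem, there is a flow with net outflow $\phi(x)$ at each $x$. Let
$z(e)\in[-\frac12,\frac12]$ be the net flow along $e$ from $Z^0$ to $Z^1$. The
weights $\frac12-z(e)$ lie in $[0,1]$ and sum to $h(x)$ at $x$. The incidence
matrix of $B$ is totally unimodular, so there are weights in $\{0,1\}$ with the
same sums.
\end{proof}

\subsection{Probabilistic tools}

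We use Chernoff's bound and the general local lemma \cite{AS}. We also use
McDiarmid's inequality \cite{McD}: if $Y$ is a function of independent
variables and the $i$th variable can change $Y$ by at most $c_i$, then
$\Prob(|Y-\E Y|\ge z)\le2\exp(-2z^2/\sum c_i^2)$. The next lemma is a form of
the tail bound in \cite{GLSS}.

\begin{lemma}\label{lem:read}
Let $Y$ be a sum of indicators $Y_i$, each a function of some members of a
family of independent variables. If each variable is used by at most $R$
indicators, then $\Prob(Y\le\E Y/2)\le\exp(-\E Y/(8R))$.
\end{lemma}

\begin{proof}
Finner's generalized H\"older inequality \cite{Finner} gives
\[
 \E\,2^{-Y/R}\le\prod_i\bigl(\E\,2^{-Y_i}\bigr)^{1/R}\le e^{-\E Y/(2R)}.
\]
Apply Markov's inequality and use $(1-\log2)/2>1/8$.
\end{proof}

\begin{lemma}\label{lem:lll}
Fix $c,C>0$ and let $d$ be large. Consider finitely many events in a product
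space, each with a positive integer weight. Suppose that an event of weight $w$
has probability at most $e^{-cmw}$ and uses at most $d^Cw$ variables. Suppose
also that each variable is used by at most $d^{Cw}$ events of weight $w$. Then,
with positive probability, none of the events occurs.
\end{lemma}

\begin{proof}
Assign $x_A:=e^{-cmw/2}$ to an event $A$ of weight $w$. As $m\ge\log^2d$, the
sum of $x_A$ over the events using one variable is at most
$\sum_{w\ge1}d^{Cw}e^{-cmw/2}\le d^{-C}$. So the product of $1-x_{A'}$ over the
events $A'$ sharing a variable with $A$ is at least $e^{-2w}\ge e^{-cmw/2}$.
This is the hypothesis of the local lemma.
\end{proof}

\subsection{The random construction}

By Dirac's theorem, $G$ has a perfect matching if $N\le2d$, and its complement
has one if $N\ge2d+2$. Fix such a matching and call the ends of each of its
edges \emph{partners}. Either all pairs of partners are adjacent in $G$, or
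none are. Make the following independent choices.
\begin{enumerate}
\item For each pair $\{v,v'\}$ of partners, choose a uniformly random
\emph{label} $\ell(v)=(\ell_0(v),\dots,\ell_m(v))\in\mathbb F_2^{m+1}$, and set
$\ell(v'):=\ell(v)+(1,\dots,1)$.
\item For each edge of $G$, choose a uniformly random \emph{mark} in $[m]$, and
independently \emph{flag} the edge with probability $\theta$.
\end{enumerate}
Thus there is one \emph{pair variable} for each pair of partners and one
\emph{edge variable} for each edge.

An edge $uv$ is \emph{split by $j$} if $\ell_j(u)\ne\ell_j(v)$. Put
$X_h:=\{v:\ell_0(v)=h\}$ for $h\in\{0,1\}$, so that $|X_0|=|X_1|$. An edge is
\emph{inner} if it lies inside $X_0$ or inside $X_1$. For $j\in[m]$, define
\begin{align*}
 R_j&:=\{\text{inner edges for which $j$ is the least index that splits them}\},\\
 B_j&:=\{\text{edges of mark $j$ that are split by both $0$ and $j$}\}.
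\end{align*}
The graph $R_j\cup B_j$ is bipartite, with sides determined by $\ell_j$. We
shall complete $R_j$ to a regular graph using the \emph{reservoir} $B_j$.

Let $\Gamma_j\subseteq\Gamma$ consist of the lifts of the edges of mark $j$.
For $\sigma\in\mathbb F_2$, put
\[
 Z_{j,\sigma}:=\{(v,i):\ell_0(v)=i,\ \ell_j(v)=i+\sigma\}.
\]
Each $v\in V$ has exactly one lift in $Z_{j,0}\cup Z_{j,1}$. Projection
identifies the disjoint union of $\Gamma_j[Z_{j,0}]$ and $\Gamma_j[Z_{j,1}]$
with $B_j$. A vertex of $\Gamma$ lies in $Z_{j,\sigma}$ with probability $1/4$.
For every edge $xy$ of $\Gamma$,
\begin{equation}\label{eq:both}
 \Prob(x,y\in Z_{j,\sigma})\ge1/16,
\end{equation}
since this probability is $1/4$ when $x,y$ are lifts of partners and $1/16$
otherwise.

Put $y_j(v):=\deg_{R_j}(v)+\frac12\deg_{B_j}(v)$. The contribution of an edge
$uv$ to $y_j(v)$ depends only on its mark and on $\ell(u)+\ell(v)$. Given
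$\ell(v)$, this sum is uniform unless $u$ is the partner of $v$. By the choice
of partners, $\E[y_j(v)\mid\ell(v)]$ is therefore a constant $\bar y_j$,
independent of $v$ and $\ell(v)$. Put $r_j:=\lfloor\bar y_j\rfloor$ and define
the \emph{excess}
\begin{equation}\label{eq:excess}
 \phi_{j,\sigma}(v,i):=
 \begin{cases}(-1)^i\bigl(y_j(v)-r_j\bigr)&\text{if }(v,i)\in Z_{j,\sigma},\\
 0&\text{otherwise}.\end{cases}
\end{equation}
Its expectation is $(-1)^i(\bar y_j-r_j)/4$, and hence
\begin{equation}\label{eq:mean}
 \E\,Q\phi_{j,\sigma}=0.
\end{equation}

\begin{lemma}\label{lem:sum}
For both values of $\sigma$, the total sum of $\phi_{j,\sigma}$ is
\[
 \Delta_j:=e(R_j[X_0])-e(R_j[X_1]).
\]
This remains true if $R_j$ is replaced, in $y_j$ and in $\Delta_j$, by any set
of inner edges split by $j$.
\end{lemma}

\begin{proof}
Passing to partners shows that $Z_{j,\sigma}$ has equally many vertices on the
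two sides of $\Gamma$. So the terms $r_j$ cancel. An edge of
$\Gamma_j[Z_{j,\sigma}]$ contributes $\frac12-\frac12=0$. An edge of $R_j$
inside $X_h$ has exactly one end with a lift in $Z_{j,\sigma}$, and it
contributes $(-1)^h$.
\end{proof}

A \emph{local statistic} is a random function on $V(\Gamma)$ of the form
\[
 \xi(v,i)=\sum_{u:\,uv\in E}f\bigl(i,\ell(v),\ell(u),\omega(uv)\bigr),
\]
where $\omega(uv)$ is the edge variable and $f$ is a fixed function with values
in $[-1,1]$. Writing $r_j$ as a sum of $d$ terms $r_j/d$ shows that
$\phi_{j,\sigma}$ is a local statistic.

\begin{lemma}\label{lem:local}
Let $\xi$ be a local statistic and let $x=(v,i)$. Each of the inequalities
\[
 \bigl|\xi(x)-\E[\xi(x)\mid\ell(v)]\bigr|\le m\sqrt d,\qquad
 \bigl|(Q\xi)(x)-\E(Q\xi)(x)\bigr|\le t
\]
fails with probability at most $2e^{-m^2/20}$.
\end{lemma}

\begin{proof}
For the first inequality, condition on $\ell(v)$. Each remaining pair variable
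changes $\xi(x)$ by at most twice the number of neighbors of $v$ in the pair.
Each of the $d$ relevant edge variables changes it by at most $2$. The sum of
squares of these bounds is at most $12d$, and McDiarmid's inequality applies.

For the second, put $\rho(u):=Q(x,(u,0))+Q(x,(u,1))$. Then
$\rho(u)=\frac12(W^g+W^{g+1})(v,u)$. So both $\rho$ and $W\rho$ are probability
vectors with entries at most $\beta$. A pair variable changes $(Q\xi)(x)$ by at
most the sum of $2d(\rho+W\rho)(u)$ over the two vertices $u$ of the pair. These
bounds are at most $8d\beta$ and have sum $4d$. The variable of an edge $uu'$
changes $(Q\xi)(x)$ by at most $2(\rho(u)+\rho(u'))$. These bounds are at most
$4\beta$ and have sum $2d$. The total sum of squares is at most $40d^2\beta$,
and $t^2=m^2d^2\beta$.
\end{proof}

\section{Proof of the classification}\label{sec:3}

We first find an outcome of the construction with five properties, and then
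turn it into a $1$-factorization. When $j$ and $\sigma$ are fixed, abbreviate
\[
 Z:=Z_{j,\sigma},\qquad B:=\Gamma_j[Z],\qquad
 b(U):=e_B(U,Z\setminus U)\quad(U\subseteq Z).
\]
For any $x\in V(\Gamma)$, let $P(x)$ be the set of $\Gamma_j$-neighbors of $x$
in $Z$. If $x\in Z$, this is its neighborhood in $B$. Let $\kappa(v,i)$ be the
number of flagged edges at $v$.

\begin{definition}\label{def:good}
An outcome is \emph{good} if it has the following properties.
\begin{enumerate}
\item[(G1)] Every edge of $G$ is split by some $j\in[m]$.
\item[(G2)] For all $j,\sigma$, we have
$\|\phi_{j,\sigma}\|_\infty\le1+m\sqrt d$ and $\|Q\phi_{j,\sigma}\|_\infty\le t$.
\item[(G3)] We have $\|\kappa\|_\infty\le\theta d+m\sqrt d$ and
$\|Q\kappa\|_\infty\le\theta d+t$.
\item[(G4)] For $2\le j\le m$ and $h\in\{0,1\}$, at least $2mNt$ flagged edges
inside $X_h$ are split by both $1$ and $j$.
\item[(G5)] For all $j,\sigma$ and every $U\subseteq Z$, there is
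$S\subseteq V(\Gamma)$ with
\[
 |U\mathbin\triangle(S\cap Z)|\le\frac{m^2b(U)}d,\qquad |\partial S|\le m^6b(U).
\]
\end{enumerate}
\end{definition}

Property (G5) says that each cut of a reservoir is close to a cut of $\Gamma$
that is not much larger. It allows us to use the spectral gap of $G$ inside
the reservoirs.

\subsection{A good outcome exists}

\begin{theorem}\label{thm:good}
Under the hypotheses of Theorem~\ref{thm:criterion}, some outcome is good.
\end{theorem}

\begin{proof}
We list bad events, avoid all of them by Lemma~\ref{lem:lll}, and then verify
Definition~\ref{def:good}.

\step{Local events}
For each edge, declare it bad that no $j\in[m]$ splits it. This has probability
at most $2^{-m}$. Next consider the following $O(m)$ local statistics: the
functions $\phi_{j,\sigma}$, the function $\kappa$, the functions
$x\mapsto|P(x)|$ for all $j,\sigma$, and the functions $\xi_{j,h}$. Here
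$\xi_{j,h}(v,i)$ counts the edges at $v$ of the kind described in (G4). For
each statistic and each $x\in V(\Gamma)$, declare the failure of either
inequality in Lemma~\ref{lem:local} to be bad. All these events have weight
$1$.

\step{Events in case \textup{(a)}}
Call a nonempty set $F\subseteq V(\Gamma)$ \emph{linked} if it becomes connected
when vertices at distance at most $3$ in $\Gamma$ are joined. Fix $j,\sigma$.
For any $F\subseteq V(\Gamma)$, put
\[
 S(F):=\{x\in V(\Gamma):x\text{ has at least $m$ neighbors in $F$ in the graph }
 \Gamma_j\}.
\]
For linked $F$, declare the following event bad, with weight $|F|$:
\begin{equation}\label{eq:bad-a}
 |\partial S(F)|\ge m^2d|F|\qquad\text{and}\qquad
 |\partial S(F)\cap E(B)|<\frac{|\partial S(F)|}{64m}.
\end{equation}
To bound its probability, condition on the variables of all edges of $G$ that
meet the projection of $F$. This determines $S(F)$ and reveals no labels. It
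reveals the marks of at most $2d|F|$ edges of $\Gamma$.

Suppose that the first inequality in \eqref{eq:bad-a} holds. Then at least half
the edges of $\partial S(F)$ have unrevealed marks. By \eqref{eq:both}, each of
them belongs to $B$ with probability at least $1/(16m)$. The expected number
that do is thus at least $|\partial S(F)|/(32m)\ge md|F|/32$. Each variable
affects at most $4d$ edges of $\Gamma$. By Lemma~\ref{lem:read}, the event
\eqref{eq:bad-a} has probability at most $e^{-m|F|/1024}$.

\step{Events in case \textup{(b)}}
Here $G=K(2k+1,k)$ and $d=k+1$. Let $AA'$ be an edge, and let $c$ be the point
outside $A\cup A'$. For $p\in A$ and $q\in A'$, the sets
\begin{equation}\label{eq:hexagon}
 A,\quad A'-q+c,\quad A-p+q,\quad A'-q+p,\quad A-p+c,\quad A'
\end{equation}
form a hexagon in this cyclic order. Call its middle four vertices, with the
three edges joining them, a \emph{detour} of $AA'$. There is one such detour
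from each neighbor of $A$ other than $A'$ to each neighbor of $A'$ other than
$A$. The $2k^2$ interior vertices $A-p+q$ and $A'-q+p$ of these detours are
all distinct, since $k\ge3$.

The hexagon \eqref{eq:hexagon} is obtained by adding one of $p,q,c$ to one of
the sets $A-p$ and $A'-q$. It therefore has the same form relative to each of
its six edges, and each edge lies on exactly $k^2$ such hexagons. Hexagons have
even length, so they lift to $\Gamma$, and we use the same terms there. Each
edge of $\Gamma$ belongs to at most $3d^2$ detours, counted over all the edges
that they bypass.

Fix $j,\sigma$ and an edge $xy$ of $\Gamma$. A detour of $xy$ is \emph{open} if
its interior vertices lie in $Z$ and its three edges have mark $j$. By
\eqref{eq:both}, this has probability at least $1/(16m^3)$. Each variable
affects at most two detours of $xy$. Declare it bad, with weight $1$, that there
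are sets $I$ and $J$ with the following properties:
\begin{itemize}
\item $I$ consists of neighbors of $x$ other than $y$, and $J$ consists of
neighbors of $y$ other than $x$;
\item $|I|,|J|\ge d/(11m)$;
\item fewer than $d^2/(4000m^5)$ detours from $I$ to $J$ are open.
\end{itemize}
For fixed $I,J$ of these sizes, the expected number of open detours is at least
$d^2/(2000m^5)$. Lemma~\ref{lem:read} and a union bound show that the bad event
has probability at most $4^d\exp(-d^2/(32000m^5))\le e^{-m}$.

\step{Avoiding the bad events}
Each event of weight $w$ is attached to a linked set of size $w$; for the local
events and the events in case (b), take a single vertex. The event uses only
variables at vertices and edges within distance $g+3$ of the projection of this
set. At most $d^{O(1)}$ events are attached to one set, and at most $(2ed^3)^w$
linked sets of size $w$ contain a given vertex. Lemma~\ref{lem:lll} therefore
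applies, with $c=1/1024$ and $C$ depending only on $g$. Fix an outcome in which
no bad event occurs.

Property (G1) is immediate. Property (G2) follows from \eqref{eq:mean} and
$|\bar y_j-r_j|\le1$. Property (G3) holds because $\kappa(v,i)$ has mean
$\theta d$, even given $\ell(v)$. For (G4), note that
$\E\xi_{j,h}\ge\theta(d-1)/16$ everywhere and that each relevant edge is counted
at four vertices of $\Gamma$. The number of these edges is
\[
 \frac14\sum_x\xi_{j,h}(x)=\frac14\sum_x(Q\xi_{j,h})(x)
 \ge\frac N2\left(\frac{m^2t}{17}-t\right)\ge2mNt.
\]
Finally, the conditional mean of $|P(x)|$ is at least $(d-1)/(4m)$, so
\begin{equation}\label{eq:degree}
 |P(x)|\ge\frac d{5m}\qquad\text{for all $j,\sigma$ and all }x\in V(\Gamma).
\end{equation}

It remains to prove (G5). Fix $j,\sigma$ and $U\subseteq Z$, and write
$b:=b(U)$. Call the $b$ edges of $B$ between $U$ and $Z\setminus U$ \emph{cut
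edges}. If $S$ works for $U$, then $S^c$ works for $Z\setminus U$. Also
$S=\varnothing$ works for $U=\varnothing$. So assume $0<|U|\le|Z|/2$.

\step{Comparison of cuts in case \textup{(a)}}
We first claim that every $F\subseteq V(\Gamma)$ satisfies
\begin{equation}\label{eq:all-F}
 |\partial S(F)|\le64m\,|\partial S(F)\cap E(B)|+m^2d|F|.
\end{equation}
For linked $F$, this holds because \eqref{eq:bad-a} does not occur. In general,
let $F_1,F_2,\dots$ be the maximal linked subsets of $F$. The neighbors in $F$
of any one vertex lie in a single $F_i$, so $S(F)$ is the union of the sets
$S(F_i)$. Different $F_i$ are at distance greater than $3$. Hence the sets
$S(F_i)$ are disjoint and no edge joins two of them. Every term in
\eqref{eq:all-F} is therefore additive over the $F_i$, which proves the claim.

Call $x\in Z$ \emph{clear} if it meets fewer than $d/(20m)$ cut edges. At most
$40mb/d$ vertices of $Z$ are not clear. Keeping the outcome fixed, choose
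$F\subseteq U$ by including each vertex independently with probability
$10m^2/d$. For a clear $x\in U$, \eqref{eq:degree} shows that $|P(x)\cap F|$ has
mean at least $3m/2$. For a clear $x\in Z\setminus U$, its mean is at most
$m/2$. By Chernoff's bound, a clear vertex lies in $U\mathbin\triangle S(F)$
with probability at most $e^{-m/12}$. This can happen only to the at most
$(d+1)|U|$ vertices that are in $U$ or adjacent to it. The expected number of
such errors is thus at most $|U|/(3d)$.

By Markov's inequality, we can choose $F$ so that $S:=S(F)$ and
$D:=|U\mathbin\triangle(S\cap Z)|$ satisfy
\begin{equation}\label{eq:fingerprint}
 d|F|\le30m^2|U|,\qquad dD\le40mb+|U|.
\end{equation}
We have $|\partial S\cap E(B)|=b(S\cap Z)\le b+dD$. So \eqref{eq:all-F} and
\eqref{eq:fingerprint} give
\begin{equation}\label{eq:boundary}
 |\partial S|\le64m(41mb+|U|)+30m^4|U|\le m^5(b+|U|).
\end{equation}
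Both $S$ and $S^c$ have at least $|U|-D$ vertices, because $|U|\le|Z|/2$. By
\eqref{eq:exp},
\[
 \tfrac12\gamma d|U|\le|\partial S|+\tfrac12dD\le2m^5(b+|U|).
\]
Assumption (a) gives $\gamma d\ge8m^5$, and hence $|U|\le b$. Substituting this
in \eqref{eq:fingerprint} and \eqref{eq:boundary} yields $D\le41mb/d$ and
$|\partial S|\le2m^5b$. This proves (G5) in case (a).

\step{Comparison of cuts in case \textup{(b)}}
Put
\[
 S:=\{x\in V(\Gamma):|P(x)\cap U|\ge|P(x)|/2\}.
\]
By \eqref{eq:degree}, each vertex of $U\mathbin\triangle(S\cap Z)$ meets at
least $d/(10m)$ cut edges. So there are at most $20mb/d$ such vertices.

Let $xy\in\partial S$, with $x\in S$. The sets
$I:=(P(x)\cap U)\setminus\{y\}$ and $J:=P(y)\setminus(U\cup\{x\})$ both have
size at least $d/(11m)$. Hence at least $d^2/(4000m^5)$ detours from $I$ to $J$
are open. Each of them is a path in $B$ from $U$ to $Z\setminus U$, and so
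contains a cut edge. A cut edge lies in at most $3d^2$ detours. Double counting
gives
\[
 |\partial S|\le12000m^5b\le m^6b.
\]
This proves (G5) in case (b).
\end{proof}

\subsection{A good outcome implies factorability}

\begin{theorem}\label{thm:factor}
Under the hypotheses of Theorem~\ref{thm:criterion}, a good outcome yields a
decomposition of $G$ into $m+1$ regular bipartite spanning subgraphs.
\end{theorem}

\begin{proof}
By (G1), the sets $R_1,\dots,R_m$ partition the inner edges.

\step{Exact balance}
Since $Q$ preserves sums, Lemma~\ref{lem:sum} and (G2) give
$|\Delta_j|\le2Nt$. For each $j=2,\dots,m$ in turn, move $|\Delta_j|$ flagged
edges that are split by both $1$ and $j$ from $R_1$ to $R_j$. Take them inside
$X_0$ if $\Delta_j<0$, and inside $X_1$ if $\Delta_j>0$. Every inner edge split
by $1$ starts in $R_1$, and at most $2mNt$ edges are moved in total. So (G4)
provides enough edges at each step.

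Let $R'_1,\dots,R'_m$ be the resulting partition of the inner edges. Every edge
of $R'_j$ is split by $j$. For $j\ge2$, the class $R'_j$ has equally many edges
inside $X_0$ and inside $X_1$. Since $G$ is regular and $|X_0|=|X_1|$, we have
$e(G[X_0])=e(G[X_1])$. The same balance therefore holds for $R'_1$.

\step{Capacity of the reservoirs}
Fix $j,\sigma$. Define $\phi'$ by \eqref{eq:excess} with $R'_j$ in place of
$R_j$, keeping the same $r_j$. By Lemma~\ref{lem:sum}, $\phi'$ has sum zero.
Only flagged edges have moved, so $|\phi'-\phi_{j,\sigma}|\le\kappa$ pointwise.
Properties (G2) and (G3) now give
\begin{align*}
 \|\phi'\|_\infty&\le1+2m\sqrt d+\theta d\le2m^3\sqrt d,\\
 \|Q\phi'\|_\infty&\le2t+\theta d\le2m^3d\sqrt\beta.
\end{align*}
Let $U\subseteq Z$, and take $S$ from (G5). Since $\phi'$ vanishes outside $Z$,
\eqref{eq:smooth} gives
\begin{align*}
 |\phi'(U)|
 &\le\|\phi'\|_\infty\,|U\mathbin\triangle(S\cap Z)|+|\phi'(S)|\\
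 &\le\left(\frac{2m^5}{\sqrt d}+\frac{4(g+1)m^9}{\sqrt d}
     +\frac{4m^9\sqrt\beta}{\gamma}\right)b(U)\le\frac{b(U)}2.
\end{align*}
The last inequality uses \eqref{eq:hyp} and $m^9\le2\log^{18}d$.

\step{The regular subgraphs}
Apply Lemma~\ref{lem:flow} to $B=\Gamma_j[Z_{j,\sigma}]$ with
$h(v,i):=r_j-\deg_{R'_j}(v)$. The function $\phi$ in that lemma is $\phi'$
restricted to $Z$, so its hypothesis has just been verified. Do this for
$\sigma=0$ and $\sigma=1$, and project to $G$. We obtain $B'_j\subseteq B_j$
such that $H_j:=R'_j\cup B'_j$ is an $r_j$-regular spanning subgraph of $G$. It
is bipartite because all its edges are split by $j$.

Different reservoirs have different marks, so $H_1,\dots,H_m$ are
edge-disjoint. Together they contain every inner edge. The remaining edges of
$G$ thus form a regular bipartite graph with parts $X_0$ and $X_1$.
\end{proof}

\subsection{Completion of the theorems and proofs of the corollaries}
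\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Theorems~\ref{thm:good} and~\ref{thm:factor} give the decomposition. By
K\"onig's theorem, each of its parts is a union of edge-disjoint $1$-factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Even order is necessary, so suppose that $\binom nk$ is even. Put
$s:=n-2k\ge1$. The degree is $d=\binom{k+s}s\ge n-k>n/2$, which is large when
$n$ is large. The eigenvalues of $K(n,k)$ are $(-1)^i\binom{n-k-i}{k-i}$ for
$0\le i\le k$; see \cite[Section~9.4]{GR}. Therefore
\[
 \gamma=\frac s{k+s}\ge d^{-1/s},
\]
where we used $\binom{k+s}s\ge((k+s)/s)^s$. We apply
Theorem~\ref{thm:criterion} with $g=6$. If $s\ge2$, then
$\gamma d\ge\sqrt d$ and (a) holds. If $s=1$, then (b) holds. It remains to
check \eqref{eq:hyp}.

For $s\ge3$, this follows from $\gamma\ge d^{-1/3}$ and $\beta_6\le1/d$. Now let
$s\in\{1,2\}$. A walk of length $6$ from $A$ to $A'$ is determined by $A$ and
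the $s$-sets $T_1,\dots,T_6$ left uncovered by its successive edges. Moreover,
\[
 A\mathbin\triangle A'=T_1\mathbin\triangle\cdots\mathbin\triangle T_6.
\]
A point of $\bigcup T_i$ outside $A\mathbin\triangle A'$ lies in at least two
of the $T_i$, so there are at most $3s$ such points. Given $A$ and $A'$, there
are thus $O(n^{3s})$ choices for $\bigcup T_i$, and then $O(1)$ choices for the
walk. As $d=\Theta(n^s)$, we get $\beta_6=O(d^{-3})$. Since $\gamma\ge1/d$,
condition \eqref{eq:hyp} holds for large $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
The order of $K(2k+1,k)$ is $(2k+1)C_k$, which is even exactly when $k+1$ is
not a power of two. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectral}]
Part (i) is Theorem~\ref{thm:criterion} with $g=1$, since $\beta_1=1/d$.

For (ii), we use standard facts from \cite[Chapter~9]{BH}. Let $G$ be a
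connected strongly regular graph of even order $N$ and degree $d$. Complete
multipartite graphs of even order have chromatic index equal to their maximum
degree \cite{HR}. We may therefore assume that the complement of $G$ is also
connected. Conference graphs have odd order, so the nontrivial eigenvalues of
$G$ are integers $a\ge1$ and $-a'\le-2$, with $aa'<d$. In particular
$a\le d/2$, and if $a\ge2$ then also $a'\le d/2$.

If $a=1$, the complement of $G$ has least eigenvalue $-2$. By Seidel's
classification, with finitely many exceptions it is a triangular graph or a
square lattice graph. Then $(d,a')$ equals $\bigl(\binom{h-2}2,h-3\bigr)$ or
$\bigl((h-1)^2,h-1\bigr)$ for some $h$. So in all cases $\lambda(G)\le d/2$ once
$N$ is large. Since $N\le d^2+1$, part (i) applies to all but finitely many
$G$.
\end{proof}

\section*{Declaration on the use of generative AI}

This paper, including its proofs, was produced by an AI system.

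\end{document}
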